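\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Completeness of the Bethe Ansatz and Exact Thermodynamics\\ for the Quantum Toda Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the asymptotic Bethe ansatz, proposed by Sutherland for the periodic quantum Toda chain, is exact in the thermodynamic limit at every density and every value of Planck's constant. The eigenstates are shown to be in bijection with sets of Bethe integers, and to satisfy the Bethe equations up to an error exponentially small in the number of particles. This yields the ground state energy, the phonon energies, and the Yang--Yang equation for the free energy of thermal and generalised Gibbs ensembles, together with a large deviation principle. The starting point is the completeness of the separation of variables.
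\end{abstract}

\section{Introduction}

The Bethe ansatz solves a many-body problem in two steps. At finite size, it attaches to each eigenstate a set of integers and a set of rapidities. At infinite size, it turns the count of these integers into a nonlinear integral equation for the free energy. The second step was devised by Yang and Yang \cite{YY} for the $\delta$-function Bose gas and made rigorous by Dorlas, Lewis and Pul\'e \cite{DLP}. The first step relies on the eigenfunctions being finite sums of plane waves, and this fails for the quantum Toda chain.

In 1978, Sutherland \cite{Su} proposed to write Bethe equations for the Toda chain nonetheless, using only the two-body phase shift, and computed the ground state and its excitations. The thermodynamics was then worked out on the same hypothesis \cite{HM,Op,Th}, which also underlies the generalised hydrodynamics of the model \cite{Sp2}. The heuristic behind it assumes that the particles are mostly far apart, whereas the chain is a solid, and the equations are not exact at finite size \cite{FF,SS}. For the classical chain, the thermodynamic predictions have been established by random matrix methods \cite{GM,Sp1}; see also \cite{Br}. For the quantum chain they have, to our knowledge, remained conjectures.

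The exact approach to the model is the separation of variables (SoV), initiated by Gutzwiller \cite{Gu} and Sklyanin \cite{Sk} and developed by Pasquier and Gaudin \cite{PG} and by Kharchev and Lebedev \cite{KL}. Its analytic basis is the unitarity of the SoV transform. This was proved within the quantum inverse scattering method by Kozlowski \cite{Ko}, and Derkachov, Kozlowski and Manashov \cite{DKM} reduced it to Gustafson's integrals, for the Toda chain and for the $\mathrm{SL}(2,\R)$ spin chains. An \cite{An} showed that every eigenstate of the periodic chain comes from an entire solution of the Baxter equation. The resulting quantisation conditions were put in the form of an integral equation by Nekrasov and Shatashvili \cite{NS} and by Kozlowski and Teschner \cite{KT}. These results tell one how to recognise an eigenvalue at a fixed number $N$ of particles. They do not enumerate the eigenvalues, and they do not control the limit $N\to\infty$.

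The present work addresses both questions. Consider the Hamiltonian
\begin{equation}\label{H}
H=\frac12\sum_{j=1}^Np_j^2+\sum_{j=1}^{N-1}e^{x_j-x_{j+1}}+e^{-\ell}e^{x_N-x_1},\qquad p_j=-i\partial_{x_j},
\end{equation}
where the length $\ell=\nu N$ of the ring is a real number of either sign. The conserved charges of an eigenstate are encoded in the zeros $\tau_1,\dots,\tau_N$ of the eigenvalue of the transfer matrix, and its energy is $\frac12\sum\tau_j^2$. Put
\[
\theta(x)=2\im\log\Gamma(1+ix),\qquad T(x)=\frac{\theta'(x)}{2\pi}.
\]
We establish the following results.
\begin{itemize}
\item At zero total momentum, the eigenstates are in bijection with the sets of integers $I_1<\dots<I_N$ taken modulo a common shift (Theorem~\ref{thm:complete}).
\item The $\tau_j$ are real and distinct. For bounded $\nu$ and bounded energy per particle, they satisfy
\begin{equation}\label{BA}
\ell\tau_j+\sum_{k=1}^N\theta(\tau_j-\tau_k)=2\pi(I_j-\bar I)+O(e^{-cN}),\qquad \bar I=\frac1N\sum_kI_k
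\end{equation}
(Theorem~\ref{thm:BA}). These are Sutherland's equations. His ground state and phonon energies follow (Theorem~\ref{thm:ground}).
\item For every $\beta>0$ and $\nu\in\R$, one has $N^{-1}\log\operatorname{Tr}e^{-\beta H}\to\nu P-\mu$, where
\[
\varepsilon(u)=\frac{\beta u^2}2-\mu-\int_\R T(u-v)\log\big(1+e^{-\varepsilon(v)}\big)\dd v,\qquad
P=\frac1{2\pi}\int_\R\log\big(1+e^{-\varepsilon}\big),
\]
and $P$ is determined by $\nu$. The same holds with $\beta u^2/2$ replaced by any continuous potential of at least quadratic growth. The distribution of the $\tau_j$ obeys a large deviation principle governed by the Yang--Yang entropy (Theorem~\ref{thm:main}).
\end{itemize}

The method is to prove that the solution $q$ of the Baxter equation has only real zeros, by adapting P\'olya's argument for the Macdonald function \cite{Po}. The Baxter equation then takes the form of a first order recursion with a correction of modulus at most one. This gives bounds which are uniform in $N$ and in the state. Treating the zeros of $q$ and of the transfer matrix through a single counting function is a known device \cite{DDV}, used for the $\mathrm{SL}(2,\R)$ chain in \cite{FRS}. Labelling Toda eigenstates by numbers of zeros of $q$ is suggested by semiclassical quantisation \cite{PG,Sm}. The variational principle is that of \cite{DLP,YY}.

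Section~\ref{sec:prelim} recalls the result of the SoV method that we use. Section~\ref{sec:baxter} derives the Bethe equations and Section~\ref{sec:complete} proves their completeness. Section~\ref{sec:thermo} takes the thermodynamic limit. The Yang--Yang equation is solved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Let $N\ge2$. No generality is lost by setting $\hbar=1$ in \eqref{H}: a shift of the coordinates turns the Hamiltonian with parameters $(\hbar,\ell)$ into $\hbar^2$ times the one with parameters $(1,\ell+2N\log\hbar)$. The transfer matrix
\[
\mathsf t(u)=\operatorname{tr}\left[\begin{pmatrix}1&0\\0&e^{-\ell}\end{pmatrix}\mathsf L_1(u)\cdots\mathsf L_N(u)\right],\qquad
\mathsf L_j(u)=\begin{pmatrix}u-p_j&e^{x_j}\\-e^{-x_j}&0\end{pmatrix},
\]
generates commuting differential operators, among which are $H$ and the total momentum. We work at zero total momentum, that is, on the space $\mathfrak h=L^2(\{x\in\R^N:\sum x_j=0\})$. The potential is confining there, so $H$ has compact resolvent. By an \emph{eigenstate} we mean a joint eigenfunction of the $\mathsf t(u)$ in $\mathfrak h$, up to a scalar factor. Its eigenvalue $t(u)=\prod_j(u-\tau_j)$ is a real polynomial, with
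\[
\sum_j\tau_j=0,\qquad E=\frac12\sum_j\tau_j^2 .
\]
We call the $\tau_j$ the \emph{roots}. States of nonzero momentum are obtained by a boost, which replaces $\tau_j$ by $\tau_j+v$.

The following theorem is our only input on the model. It is the outcome of the completeness of the SoV representation.

\begin{Theorem}[\cite{An,KL,PG}; see also \cite{KT}]\label{thm:SoV}
The eigenstates form an orthonormal basis of $\mathfrak h$, and different eigenstates have different eigenvalues $t$. For each eigenvalue there is an entire function $q\not\equiv0$ such that
\begin{equation}\label{Bax}
t(u)q(u)=\kappa\big(i^Nq(u+i)+i^{-N}q(u-i)\big),\qquad\kappa=e^{-\ell/2},
\end{equation}
and such that, in every horizontal strip,
\begin{equation}\label{decay}
|q(u)|\le C(1+|u|)^{N(|\im u|-1/2)}e^{-\pi N|\re u|/2}.
\end{equation}
\end{Theorem}

Here $q$ is the Pasquier--Gaudin solution, and \eqref{decay} is Stirling's formula applied to its explicit expression. Since $\overline{q(\bar u)}$ has the same properties, we always choose $q$ real on $\R$.

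We also need some properties of the kernel $T$. The standard formulae for the digamma function give
\[
\pi T(x)=\re\frac{\Gamma'}{\Gamma}(1+ix)=\Gamma'(1)+\sum_{n\ge1}\frac{x^2}{n(n^2+x^2)}=\Gamma'(1)+\int_0^\infty\frac{1-\cos kx}{e^k-1}\dd k .
\]
Thus $T$ is even and increases with $|x|$, its derivative is bounded, and $\pi T(x)=\log(1+|x|)+O(1)$. For a real signed measure $g$ of total mass zero with a finite logarithmic moment,
\begin{equation}\label{neg}
\iint T(u-v)\,g({\rm d}u)\,g({\rm d}v)=-\frac1\pi\int_0^\infty\frac{|\hat g(k)|^2}{e^k-1}\dd k\le0,
\end{equation}
with equality only if $g=0$. Finally, the Poisson formula and the recursion for the digamma function give
\begin{equation}\label{KT}
K*T=T+K,\qquad K(x)=\frac1{\pi(1+x^2)} .
\end{equation}

\section{Baxter equation: zeros and counting function}\label{sec:baxter}

Throughout this section $t$ is an eigenvalue and $\nu=\ell/N$.

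\subsection{Reality of the zeros}

Introduce
\[
\Phi(u)=\kappa^{iu}\prod_{j=1}^N\Gamma\big(-i(u-\tau_j)\big),\qquad y(u)=\frac{q(u)}{\Phi(u)} .
\]
The function $y$ is entire. Since $\kappa i^N\Phi(u+i)=t(u)\Phi(u)$, equation \eqref{Bax} becomes
\begin{equation}\label{yrec}
y(u+i)=y(u)-b(u)y(u-i),\qquad b(u)=\frac{\kappa^2}{t(u)t(u-i)} .
\end{equation}

\begin{Lemma}\label{lem:asym}
The function $y$ is bounded for $\im u\ge0$. There is a constant $c\ne0$ such that $y(u)\to c$ as $u\to\infty$ in any half-plane $\im u\ge\eta>0$. The solution of \eqref{Bax}, \eqref{decay} is unique up to a factor.
\end{Lemma}

\begin{proof}
By \eqref{decay} and Stirling's formula, in every horizontal strip
\begin{equation}\label{ystrip}
y(u)=O\big((1+|u|)^{2N\max(0,-\im u)}\big).
\end{equation}
For $\im u$ large, $\sup_{\re u}|b(u+in)|$ is summable in $n$. Hence \eqref{yrec} shows that $y$ is bounded in the upper half-plane and that $y(u+in)$ converges locally uniformly as $n\to\infty$. The limit is a bounded entire function, so it is a constant $c$, and
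\begin{equation}\label{ysum}
y(u)=c+\sum_{n\ge0}b(u+in)\,y(u+in-i).
\end{equation}
Let $u\to\infty$ with $\im u\ge\eta$, where $0<\eta\le1$. The term $n=0$ is $O(|u|^{-2N\eta})$ by \eqref{ystrip}, and the sum of the others tends to zero. Thus $y(u)\to c$.

Suppose that $c=0$. Take $u=x+i/2$ with $x$ so large that $\sum_{n\ge1}|b(u+in)|\le\frac12$, and put $M=\sup_{n\ge0}|y(u+in)|$. Applying \eqref{ysum} at the points $u+in$ gives $M\le|b(u)y(u-i)|+M/2$. Since $q$ is real, $|q(u-i)|=|q(u)|$, so that $|y(u-i)|=|t(u-i)y(u)|/\kappa$. Therefore $|y(u)|\le2\kappa|y(u)|/|t(u)|$. This forces $y(x+i/2)=0$ for all large $x$, which is impossible.

Let $q_1,q_2$ be two real solutions. The entire function $q_1(u+i)q_2(u)-q_2(u+i)q_1(u)$ is $i$-periodic up to a sign and tends to zero as $\re u\to\pm\infty$, so it vanishes. Then $q_1/q_2=y_1/y_2$ is $i$-periodic, and it equals its limit $c_1/c_2$ at $i\infty$.
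\end{proof}

\begin{Lemma}\label{lem:real}
All the zeros of $t(u)q(u)$ are real and simple.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:asym}, $q$ has order at most one. It has zeros, since it decays at both ends of $\R$. Define
\[
a(u)=(-1)^N\frac{q(u-i)}{q(u+i)} .
\]
As $q$ is real, Hadamard's factorisation gives
\begin{equation}\label{moda}
|a(u)|=\prod_h\frac{|u-i-h|}{|u+i-h|},
\end{equation}
where $h$ runs over the zeros of $q$, conjugate zeros being taken together.

By Lemma~\ref{lem:asym}, $q$ has finitely many zeros in each half-plane $\im u\ge\eta>0$. If it has a non-real zero, it therefore has a zero $u_0$ of maximal imaginary part, with $\im u_0>0$. At $u=u_0$ every factor in \eqref{moda} is at most one, and the factor $h=\bar u_0$ is smaller than one. But $q(u_0+i)\neq0$, and \eqref{Bax} gives $a(u_0)=-1$. This contradiction shows that the zeros of $q$ are real.

It follows that $|a(u)|<1$ for $\im u>0$. We rewrite \eqref{Bax} as
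\begin{equation}\label{first}
t(u)q(u)=\kappa i^Nq(u+i)\big(1+a(u)\big),
\end{equation}
and see that $tq$ has no zeros off the real line. On $\R$ we have $a=-e^{iZ}$ with a real function $Z$, and
\begin{equation}\label{Zprime}
Z'(x)=\sum_h\frac2{1+(x-h)^2}>0 .
\end{equation}
Hence the zeros of $tq$ are the points where $Z\in2\pi\Z$, and they are simple.
\end{proof}

\subsection{Bethe equations}

The \emph{counting function} $Z$ is defined up to a multiple of $2\pi$. We call the points where $Z\in2\pi\Z$ its \emph{levels}. Ordering the roots as $\tau_1<\dots<\tau_N$, we define integers $I_1<\dots<I_N$ by
\[
Z(\tau_j)=2\pi I_j .
\]
The set $I=\{I_j\}$, taken modulo translations, is the \emph{label} of the eigenstate. Equivalently, the label records the number $I_{j+1}-I_j-1$ of zeros of $q$ between $\tau_j$ and $\tau_{j+1}$.

\begin{Theorem}\label{thm:BA}
For every eigenstate there is a real constant $\zeta$ such that
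\begin{equation}\label{Z}
Z(x)=\zeta+\ell x+\sum_{j=1}^N\theta(x-\tau_j)+r(x),\qquad |r(x)|+|r'(x)|\le Ce^{-\nu/2},
\end{equation}
with an absolute constant $C$. Moreover, for every $A>0$ there are $C_A,c_A>0$ such that
\begin{equation}\label{expsmall}
\sup_\R|r|\le C_Ae^{-c_AN}\qquad\text{whenever}\qquad|\nu|\le A,\quad\sum_j\tau_j^2\le AN .
\end{equation}
\end{Theorem}

The Bethe equations follow at once. Evaluate \eqref{Z} at $x=\tau_j$ and eliminate $\zeta$ by summing over $j$. As $\theta$ is odd and $\sum\tau_j=0$, one obtains \eqref{BA} with an error of at most $2\sup|r|$. Note also that $Z'(x)\to\infty$ as $|x|\to\infty$, so that $Z$ is a bijection of $\R$.

\begin{proof}
Equation \eqref{first} reads $y(u)=y(u+i)(1+a(u))$. By Lemma~\ref{lem:asym},
\begin{equation}\label{prod}
y(u)=c\prod_{n\ge0}\big(1+a(u+in)\big),\qquad\im u\ge0 .
\end{equation}
For real $x$, the function $Z(x)$ equals $-2\arg q(x+i)$ up to a constant. Writing $q=\Phi y$, we obtain the representation \eqref{Z} with
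\begin{equation}\label{r}
r(x)=-2\sum_{n\ge1}\im\log\big(1+a(x+in)\big).
\end{equation}

Since the zeros of $q$ are real, $|q(x+is)|$ increases with $|s|$. For $\im u\ge\frac12$ we thus have $|q(u-i)|\le|q(u)|$, and \eqref{first} gives
\begin{equation}\label{abound}
|a(u)|\le\Big|\frac{q(u)}{q(u+i)}\Big|\le\frac{2\kappa}{|t(u)|}\le2\Big(\frac{e^{-\nu/2}}{\im u}\Big)^N .
\end{equation}
In addition $|a|\le1$ and $|\im\log(1+a)|\le\frac\pi2|a|$. Formula \eqref{r} therefore extends $r$ to a harmonic function in the strip $|\im x|\le\frac12$. As $N\ge2$, this function is bounded by
\[
\pi\sum_{n\ge1}\min\big(1,8e^{-\nu}n^{-2}\big)\le 4\sqrt2\,\pi e^{-\nu/2}.
\]
The gradient estimate for harmonic functions completes the proof of \eqref{Z}.

We turn to \eqref{expsmall}, for which we may assume $N\ge4$. Put $w=e^{A/2}$ and $R=\sqrt{2A}$. At least $N/2$ roots lie in $[-R,R]$. By \eqref{abound}, the terms of \eqref{r} with $n\ge2w$ add up to at most $C_A2^{-N}$. Fix $n<2w$. If $|x|\ge R+4w^2$, then $|t(x+in)|\ge(2w)^N$, and hence $|a(x+in)|\le2^{1-N}$.

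Let now $|x|<R+4w^2$. The function $Z$ increases by at least $2\pi(N/2-1)$ on $[-R,R]$, and $|Z''|\le Z'$ by \eqref{Zprime}. Hence $Z'(x)\ge c_AN$. Finally, \eqref{moda} and the inequality $\log(1+s)\ge s/(1+s)$ give
\[
-2\log|a(x+in)|\ge\sum_h\frac{4n}{(x-h)^2+(n+1)^2}\ge\frac{2n}{(n+1)^2}Z'(x).
\]
Thus the remaining terms of \eqref{r} are exponentially small as well.
\end{proof}

\begin{Lemma}\label{lem:diam}
If $|\nu|\le A$ and $I_N-I_1\le AN$, then $\max_j|\tau_j|$ is bounded by a constant depending only on $A$.
\end{Lemma}

\begin{proof}
Put $D=\tau_N-\tau_1$, so that $|\tau_j|\le D$. Since $\theta$ is odd and convex on $[0,\infty)$, equation \eqref{Z} gives
\[
2\pi(I_N-I_1)\ge\ell D+\sum_k\big[\theta(\tau_N-\tau_k)+\theta(\tau_k-\tau_1)\big]-C_A\ge N\big(\nu D+2\theta(D/2)\big)-C_A .
\]
It remains to note that $\theta(x)/x\to\infty$ as $x\to\infty$.
\end{proof}

\section{Completeness}\label{sec:complete}

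\begin{Theorem}\label{thm:complete}
For every $N\ge2$ and $\ell\in\R$, the label defines a bijection between the eigenstates and the $N$-element subsets of $\Z$ modulo translations. The ground state has the label $\{1,\dots,N\}$.
\end{Theorem}

We first prove injectivity by a maximum principle. We then show that the set of labels which occur does not depend on $\ell$, and identify it as $\ell\to+\infty$.

\begin{Lemma}\label{lem:inj}
Two eigenstates with the same $\ell$ and the same label coincide.
\end{Lemma}

\begin{proof}
Normalise the two counting functions so that $Z(\tau_j)=\tilde Z(\tilde\tau_j)=2\pi I_j$. The zeros of $q$ and $\tilde q$ are then indexed by the integers $k\notin I$, with $Z(h_k)=\tilde Z(\tilde h_k)=2\pi k$. As $\sum\tau_j=\sum\tilde\tau_j$ and $\theta''$ is bounded, \eqref{Z} shows that $Z-\tilde Z$ is bounded. Since $Z'\to\infty$, the differences $\delta_k=h_k-\tilde h_k$ tend to zero as $|k|\to\infty$. By \eqref{Zprime} there is a constant $c_0$ such that, for all real $x$ and $s$,
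\begin{equation}\label{slide}
Z(x+s)-\tilde Z(x)=c_0+2\sum_{m\notin I}\big[\arctan(x+s-h_m)-\arctan(x-\tilde h_m)\big].
\end{equation}
The series converges absolutely because $\sum(1+h_m^2)^{-1}<\infty$.

Suppose that some $\delta_m$ is positive. Let $s=\delta_k$ be the largest one and take $x=\tilde h_k$. The left-hand side of \eqref{slide} vanishes, while the series is positive. Hence $c_0<0$. In the same way, $c_0>0$ if some $\delta_m$ is negative. So the $\delta_m$ do not take both signs.

Assume that they are nonnegative and not all zero. Then \eqref{slide} with $s=0$ gives $Z<\tilde Z$ everywhere. This implies $\tau_j>\tilde\tau_j$ for all $j$, although both sets of roots sum to zero. The opposite sign is excluded by symmetry. Therefore $\delta_m=0$ for all $m$, whence $Z=\tilde Z$ and $t=\tilde t$. Theorem~\ref{thm:SoV} concludes the proof.
\end{proof}

\begin{Lemma}\label{lem:stab}
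Fix $N$, let $\ell_m\to\ell$, and let $\Psi_m$ be normalised eigenstates at $\ell_m$ with bounded energies. Then a subsequence converges in $\mathfrak h$ to an eigenstate $\Psi$ at $\ell$, and along it $\Psi_m$ eventually has the same label as $\Psi$.
\end{Lemma}

\begin{proof}
The roots are bounded, and the $\Psi_m$ are bounded in the form domain of $H$, which does not depend on $\ell$ and is compactly embedded in $\mathfrak h$. Along a subsequence, $\Psi_m\to\Psi$ and $t_m\to t$. Passing to the limit in the sense of distributions gives $\mathsf t(u)\Psi=t(u)\Psi$.

Normalise $q_m$ so that its constant $c$ in Lemma~\ref{lem:asym} has modulus one. By \eqref{prod} and \eqref{abound}, we have $|y_m|\le C$ in the upper half-plane and $|y_m(u)|\to1$ as $\im u\to\infty$, uniformly in $m$. Since $|q_m(x+is)|$ increases with $|s|$, the $q_m$ are locally bounded in $\mathbb C$. A further subsequence converges to a nonzero real solution $q$ of \eqref{Bax}, with $|q|\le C|\Phi|$ in the upper half-plane. This solution satisfies \eqref{decay}, so it is the one attached to $\Psi$. The zeros of $t_mq_m$ and of $tq$ are real and simple. By Hurwitz's theorem, the numbers of zeros of $q_m$ between consecutive roots are eventually those of $q$.
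\end{proof}

\begin{Lemma}\label{lem:large}
For fixed $N$, every label occurs for all sufficiently large $\ell$.
\end{Lemma}

\begin{proof}
Put $\Lambda(I)=2\pi^2\sum_j(I_j-\bar I)^2$. Fix a number $\Lambda$ which is not of this form, and let $d$ be the number of labels with $\Lambda(I)<\Lambda$.

In the variables $z=x/\ell$, the operator $\ell^2H$ is $-\frac12\Delta$ plus a potential which, as $\ell\to+\infty$, tends to zero locally uniformly in the open simplex $z_1<\dots<z_N<z_1+1$, $\sum z_j=0$. The functions $\det_{j,k}\big(e^{2\pi i(I_j-\bar I)z_k}\big)$ are linearly independent Dirichlet eigenfunctions of $-\frac12\Delta$ on this simplex, with eigenvalues $\Lambda(I)$. Approximating them by compactly supported functions and using the min-max principle, we find at least $d$ eigenstates with $\ell^2E<\Lambda$ when $\ell$ is large.

For any such eigenstate $\tau_j=O(1/\ell)$, and \eqref{Z} gives $\ell\tau_j=2\pi(I_j-\bar I)+o(1)$. Hence $\Lambda(I)=\ell^2E+o(1)$. The values of $\Lambda(I)$ are discrete, so $\Lambda(I)<\Lambda$ for large $\ell$. By Lemma~\ref{lem:inj} these eigenstates have distinct labels, so all $d$ labels occur.
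\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Fix a label, and consider the set of those $\ell$ at which it occurs. This set is nonempty by Lemma~\ref{lem:large}, and closed by Lemmas~\ref{lem:diam} and~\ref{lem:stab}.

To see that it is open, let $\Psi$ carry the label at $\ell$, and let $\ell_m\to\ell$. Choose $\Lambda$ above the energy of $\Psi$ and outside the spectrum of $H$. The eigenvalues of $H$ are continuous in $\ell$ by the min-max principle, so for large $m$ the number $d$ of eigenstates below $\Lambda$ is the same at $\ell_m$ and at $\ell$. By Lemma~\ref{lem:stab}, along a subsequence these converge to $d$ orthonormal eigenstates below $\Lambda$ at $\ell$. As the joint spectrum is simple, one of the limits is $\Psi$, up to a phase. Hence the label occurs at $\ell_m$ along a subsequence. Since the sequence $\ell_m$ was arbitrary, the set is open, and therefore equal to $\R$.

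The lowest eigenvalue of a confining Schr\"odinger operator is simple. By Lemma~\ref{lem:stab}, the label of the ground state is thus locally constant in $\ell$. For large $\ell$ it minimises $\Lambda(I)$, so it is $\{1,\dots,N\}$.
\end{proof}

\section{Thermodynamic limit}\label{sec:thermo}

From now on $N\to\infty$ and $\ell/N\to\nu\in\R$. To a probability measure $\rho$ with a finite second moment we associate the density of levels
\[
\sigma_\rho=\frac\nu{2\pi}+T*\rho .
\]
By \eqref{KT}, it satisfies
\begin{equation}\label{holes}
\sigma_\rho=K*(\sigma_\rho-\rho).
\end{equation}

\subsection{Ground state and phonons}

We first show that the macroscopic distribution of the integers determines that of the roots. For a map $z$, we write $z_*\rho$ for the image of the measure $\rho$.

\begin{Lemma}\label{lem:cond}
Consider a sequence of eigenstates with $|I_j|\le AN$ and $N^{-1}\sum_j\delta_{I_j/N}\to\lambda$ weakly. Then the roots are uniformly bounded, and $N^{-1}\sum_j\delta_{\tau_j}$ converges weakly to a measure $\rho$. It is the only compactly supported probability measure of mean zero such that $\sigma_\rho\ge0$ and $z_*\rho=\lambda$ for some primitive $z$ of $\sigma_\rho$.
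\end{Lemma}

\begin{proof}
The roots are bounded by Lemma~\ref{lem:diam}. Let $\rho$ be a limit point of their empirical measures. By \eqref{Z}, along a subsequence $Z/(2\pi N)$ converges locally uniformly to a primitive $z$ of $\sigma_\rho$. This function is nondecreasing, and $z_*\rho=\lambda$. It remains to prove uniqueness.

Let $(\rho_1,z_1)$ and $(\rho_2,z_2)$ be two such pairs. The measure $\lambda$ has no atoms, since the $I_j$ are distinct integers. If $G$ is its distribution function, that of $\rho_k$ is therefore $G\circ z_k$. The difference $g=G\circ z_1-G\circ z_2$ has compact support, and $\int g=0$ because the means are equal. Furthermore, $z_1-z_2$ equals $T*g$ plus a constant. Since $G$ is nondecreasing,
\[
0\le\int g\,(z_1-z_2)=\int g\,(T*g).
\]
By \eqref{neg}, $g=0$.
\end{proof}

\begin{Theorem}\label{thm:ground}
For every $\nu$ there is a unique pair consisting of $k>0$ and a probability density $\rho$ on $[-k,k]$ such that
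\begin{equation}\label{suth}
\rho(u)=\frac\nu{2\pi}+\int_{-k}^kT(u-v)\rho(v)\dd v,\qquad|u|\le k .
\end{equation}
The ground state energy satisfies $E_0/N\to\frac12\int u^2\rho(u)\dd u$.

Let $\chi$ be the odd solution of $\chi(u)=u+\int_{-k}^kT(u-v)\chi(v)\dd v$. Fix $M$, and consider the eigenstates with $I_j=j+\#\{m\le M:J_m<j\}$, where $J_m/N\to\int_{-k}^{h_m}\rho$ and $|h_m|\le k$. Their energies satisfy
\[
E-E_0\longrightarrow\sum_{m=1}^M\omega(h_m),\qquad\omega(h)=\int_h^k\chi(u)\dd u .
\]
\end{Theorem}

\begin{proof}
For the ground state, $\lambda$ is the uniform measure on $[0,1]$. The limit $\rho$ given by Lemma~\ref{lem:cond} thus has density $\sigma_\rho$ on the interval $z^{-1}[0,1]$, and vanishes elsewhere. By uniqueness, it is even. This gives \eqref{suth} and the limit of $E_0/N$. Conversely, a nonnegative solution of \eqref{suth} has $\sigma_\rho\ge0$ on all of $\R$, because $T$ increases with $|x|$. After a translation, Lemma~\ref{lem:cond} identifies it with the limit just found.

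By \eqref{holes}, $\sigma=\sigma_\rho$ is strictly positive on $\R$. The function $\chi$ exists and is unique, because $1-T\ge1$ on odd functions on $[-k,k]$ by \eqref{neg}. Its equation defines it on all of $\R$.

Let $\tau^0$ and $\tau^0+\delta$ be the vectors of roots of the ground state and of the excited state, and put $n_j=I_j-j\in[0,M]$, with mean $\bar n$. Both empirical measures converge to $\rho$. Since the roots are ordered and bounded, $|\delta|^2=o(N)$. Subtracting the two sets of equations \eqref{BA} gives
\[
(G\delta)_j=n_j-\bar n+O(e^{-cN}),
\]
where $G$ is the average, over $\tau$ in the segment from $\tau^0$ to $\tau^0+\delta$, of the symmetric matrix
\[
\delta_{jl}\Big(\frac\ell{2\pi}+\sum_mT(\tau_j-\tau_m)\Big)-T(\tau_j-\tau_l).
\]
The bracket equals $N(\sigma(\tau_j)+o(1))$, uniformly. As $\sum\delta_j=0$, inequality \eqref{neg} gives $\langle\delta,G\delta\rangle\ge cN|\delta|^2$. Hence $|\delta|=O(N^{-1/2})$ and $\sum|\delta_j|=O(1)$.

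Put $w_j=\chi(\tau_j^0)/\sigma(\tau_j^0)$. The equation for $\chi$ shows that $(Gw)_j=N(\tau_j^0+o(1))$, uniformly in $j$. Therefore
\[
E-E_0=\langle\tau^0,\delta\rangle+o(1)=\frac1N\langle w,G\delta\rangle+o(1)=\frac1N\sum_jw_j(n_j-\bar n)+o(1).
\]
Since $\rho=\sigma$ on $[-k,k]$ and $\chi$ is odd, the last sum converges to $\sum_m\omega(h_m)$.
\end{proof}

\subsection{Generalised Gibbs ensembles}

Let $V$ be a continuous function with $V(u)\ge cu^2-C$ for some $c>0$. We restore the motion of the centre of mass and define the partition function
\begin{equation}\label{ZN}
\mathcal Z_N(\ell,V)=\sum_{\text{eigenstates}}\int_\R\exp\Big(-\sum_{j=1}^NV(\tau_j+v)\Big)\dd v .
\end{equation}
For $V=\beta u^2/2$ it equals $\sqrt{2\pi/(\beta N)}\operatorname{Tr}_{\mathfrak h}e^{-\beta H}$. The weights in \eqref{ZN}, once normalised, define the generalised Gibbs ensemble. In it, $\rho_N=N^{-1}\sum_j\delta_{\tau_j+v}$ is a random probability measure.

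We call a probability measure $\rho$ \emph{admissible} if $\int V\dd\rho<\infty$ and $\rho$ has a density with $\rho\le\sigma_\rho$ almost everywhere on $\R$. Its Yang--Yang entropy is
\[
S_\nu(\rho)=\int_\R\sigma_\rho\,s\Big(\frac\rho{\sigma_\rho}\Big)\dd u,\qquad s(x)=-x\log x-(1-x)\log(1-x).
\]
We put
\[
\varphi(\nu,V)=\sup_{\rho\ \text{admissible}}\Big(S_\nu(\rho)-\int V\dd\rho\Big).
\]
This variational problem is solved by the following lemma, which is proved in Appendix~\ref{app}.

\begin{Lemma}\label{lem:YY}
For every $P>0$ there is a unique pair consisting of $\mu\in\R$ and a continuous function $\varepsilon$ such that $L=\log(1+e^{-\varepsilon})$ has a finite logarithmic moment and
\begin{equation}\label{YY}
\varepsilon=V-\mu-T*L,\qquad\int_\R L=2\pi P .
\end{equation}
Put $f=1/(1+e^\varepsilon)$. There is a unique pair consisting of $\nu\in\R$ and a probability density $\rho_*$ with a finite second moment such that
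\begin{equation}\label{lin}
\rho_*=f\cdot\Big(\frac\nu{2\pi}+T*\rho_*\Big),
\end{equation}
and one has $\sigma_{\rho_*}>0$. The map $P\mapsto\nu$ is a decreasing homeomorphism of $(0,\infty)$ onto $\R$. For corresponding values,
\[
\varphi(\nu,V)=\nu P-\mu,
\]
and $\rho_*$ is the only maximiser. For bounded continuous $g$, the function $\xi\mapsto\varphi(\nu,V+\xi g)$ is differentiable.
\end{Lemma}

We can now state the main result.

\begin{Theorem}\label{thm:main}
Let $\ell/N\to\nu\in\R$, and let $P$, $\mu$ and $\rho_*$ correspond to $\nu$ as in Lemma~\ref{lem:YY}. Then
\begin{equation}\label{free}
\lim_{N\to\infty}\frac1N\log\mathcal Z_N(\ell,V)=\nu P-\mu .
\end{equation}
Moreover, $\rho_N$ satisfies a large deviation principle in the weak topology, at speed $N$, with the good rate function
\[
\mathcal J(\rho)=\int V\dd\rho-S_\nu(\rho)+\nu P-\mu
\]
for admissible $\rho$, and $\mathcal J(\rho)=+\infty$ otherwise. In particular, $\rho_N\to\rho_*$ in probability.
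\end{Theorem}

In the thermal case, the free energy per particle is thus $(\mu-\nu P)/\beta$, the pressure is $P/\beta$, and the chemical potential is $\mu/\beta$.

\begin{proof}
In Steps 1 and 2 we write $\tau_j$ and $Z(u)$ for the boosted quantities $\tau_j+v$ and $Z(u-v)$. The representation \eqref{Z} remains valid for them, and $\sum\tau_j^2\ge Nv^2$.

\emph{Step 1: a rough bound.} By \eqref{Z},
\begin{equation}\label{Zup}
Z'(u)\le CN\big(\log(2+|u|)+m\big),\qquad m=\frac1N\sum_j\log(2+|\tau_j|).
\end{equation}
Number the levels by $\Z$, giving the number $0$ to the first nonnegative one, and let $k_j$ be the number of $\tau_j$. Then $|k_j|\le1+CN|\tau_j|(\log(2+|\tau_j|)+m)$. Chebyshev's sum inequality gives $m\sum|\tau_j|\le\sum|\tau_j|\log(2+|\tau_j|)$. By the growth of $V$, it follows that
\[
\frac12\sum_jV(\tau_j)\ge\frac1N\sum_j|k_j|+c'Nv^2-CN
\]
with $c'>0$. For fixed $v$, the set $\{k_j\}$ determines the eigenstate, by Lemma~\ref{lem:inj}. Hence
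\[
\mathcal Z_N(\ell,V/2)\le e^{CN}\prod_{k\in\Z}\big(1+e^{-|k|/N}\big)\le e^{C'N}.
\]
Consequently, the part of \eqref{ZN} where $\sum V(\tau_j)>AN$ is at most $e^{(C'-A/2)N}$.

\emph{Step 2: the upper bound.} Choose $A$ so large that $C'-A/2<\nu P-\mu$, and restrict \eqref{ZN} to $\sum V(\tau_j)\le AN$. Then $|v|\le C_A$, and \eqref{Zup} gives $Z'(u)\le C_AN\log(2+|u|)$. By \eqref{YY} and \eqref{Z},
\begin{equation}\label{weight}
\sum_jV(\tau_j)=N\mu-\ell P+\sum_j\varepsilon(\tau_j)+\frac1{2\pi}\int_\R L\,Z'\dd u+O(1).
\end{equation}

Fix $v$ and $M>0$. Since $T*L$ grows logarithmically, we can choose $R$ such that
\[
\varepsilon(u)\ge M+C_A|u|\log(2+|u|)\qquad\text{for }|u|\ge R.
\]
If a root $\tau_j$ is the $k$-th level outside $[-R,R)$ on its side, then $\varepsilon(\tau_j)\ge M+(k-1)/N$.

Divide $[-R,R)$ into finitely many intervals on each of which $\varepsilon$, and hence $L$, varies by less than $\delta$. Let $\varepsilon_i$ and $L_i$ be their values at the left end of the $i$-th interval. Let $N_i$ and $m_i$ be the numbers of levels and of roots in this interval. Since $L\ge0$,
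\[
\sum_j\varepsilon(\tau_j)+\frac1{2\pi}\int LZ'\ge\sum_i(m_i\varepsilon_i+N_iL_i)+\sum_{\text{outer roots}}\Big(M+\frac{k-1}N\Big)-C_{A,R}\,\delta N-O(1).
\]

As $N_i=O(N)$, the vector $(N_i)$ takes polynomially many values. Once it is fixed, an eigenstate is determined by which of the levels are roots, again by Lemma~\ref{lem:inj}. Summing the exponential of minus the first two terms on the right over all such choices gives at most
\[
\prod_i\Big[(1+e^{-\varepsilon_i})e^{-L_i}\Big]^{N_i}\prod_{k\ge1}\big(1+e^{-M-(k-1)/N}\big)^2\le\exp\big(2e^{-M}(N+1)\big),
\]
because each square bracket equals one. Inserting this in \eqref{weight} and integrating over $v$, we obtain
\[
\limsup\frac1N\log\mathcal Z_N\le\nu P-\mu+C_{A,R}\,\delta+2e^{-M}.
\]
It remains to let $\delta\to0$ and then $M\to\infty$.

\emph{Step 3: the lower bound.} Let $\rho$ be the normalised restriction of $\rho_*$ to $[-R,R]$. Since $\sigma_{\rho_*}(u)\ge c\log(2+|u|)$, the ratio $\sigma_\rho/\sigma_{\rho_*}$ tends to one uniformly as $R\to\infty$. As $\sup f<1$, the density $\rho$ is admissible for large $R$, with $\sigma_\rho>0$. By dominated convergence,
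\[
S_\nu(\rho)-\int V\dd\rho\longrightarrow\nu P-\mu\qquad(R\to\infty).
\]

Fix $R$, and let $z$ be a primitive of $\sigma_\rho$. The measure $\lambda=z_*\rho$ has compact support and density $(\rho/\sigma_\rho)\circ z^{-1}<1$. A change of variables gives $\int s(\lambda(w))\dd w=S_\nu(\rho)$.

Divide the support of $\lambda$ into intervals of length $\delta$. In each dilated interval $NB$, choose $N\lambda(B)$ integers in all possible ways, rounding so that the total is $N$. Let $\delta\to0$ slowly with $N$. By Stirling's formula and the concavity of $s$, this produces at least $\exp(NS_\nu(\rho)-o(N))$ sets $I$, whose rescaled empirical measures converge to $\lambda$ uniformly. Each label arises from $O(N)$ of these sets.

By Theorem~\ref{thm:complete}, every one of these labels belongs to an eigenstate. By Lemma~\ref{lem:cond}, the roots of these eigenstates are bounded, and their empirical measures converge uniformly to the translate of $\rho$ with mean zero. Restricting $v$ to an interval of length $1/N$ around the mean of $\rho$, we get
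\[
\liminf\frac1N\log\mathcal Z_N\ge S_\nu(\rho)-\int V\dd\rho .
\]
Letting $R\to\infty$ proves \eqref{free}.

\emph{Step 4: large deviations.} By Step 1, the laws of $\rho_N$ are exponentially tight. For bounded continuous $g$, formula \eqref{free} gives
\[
\frac1N\log\mathbb E\,e^{-N\int g\dd\rho_N}\to\varphi(\nu,V+g)-\varphi(\nu,V)=\sup_\rho\Big(-\int g\dd\rho-\mathcal J(\rho)\Big).
\]
This limit is finite and, by Lemma~\ref{lem:YY}, Gateaux differentiable in $g$. An exponentially tight family with these properties satisfies the large deviation principle, the rate function being the Legendre transform of the limit \cite[Corollary 4.6.14]{DZ}. To identify this transform with $\mathcal J$, it suffices to check that $\mathcal J$ is convex and lower semicontinuous.

Convexity holds because $\sigma_\rho$ is affine in $\rho$ and $(\rho,\sigma)\mapsto\sigma s(\rho/\sigma)$ is concave. Next, $\mathcal J(\rho)\ge\frac12\int V\dd\rho-\varphi(\nu,V/2)+\varphi(\nu,V)$, so the second moment is bounded on each sublevel set. Along a weakly convergent sequence in such a set, $\sigma_\rho$ converges locally uniformly and is uniformly $O(\log(2+|u|))$. The limit is therefore admissible, and by concavity the entropy integral over a bounded interval is upper semicontinuous. Its tails are uniformly small, since $\sigma s(\rho/\sigma)\le|u|\rho+e^{-|u|}\sigma$. As $\int V\dd\rho$ is lower semicontinuous, so is $\mathcal J$.
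\end{proof}

\section{Summary}

Starting from the Baxter equation supplied by the separation of variables, we enumerated the eigenstates of the periodic quantum Toda chain and showed that they obey Sutherland's equations with exponential accuracy. This proves the predictions of the asymptotic Bethe ansatz for the ground state, the phonons and the equilibrium thermodynamics, with no restriction on density, temperature or Planck's constant. No wave function of Bethe type is used. Its role is played by the reality of the zeros of $q$, which makes the estimates uniform in $N$. Correlation functions and the hydrodynamic equations of the chain are not addressed here.

\appendix
\section{Solution of the Yang--Yang equation}\label{app}

We prove Lemma~\ref{lem:YY} in three steps.

\medskip\noindent{\bf I. The nonlinear equation.}
The kernel $T$ is Lipschitz, and $|T(u-v)-T(v)|\le C\log(2+|u|)$ for all $v$. Hence, for every $L\ge0$ of mass $2\pi P$ with a finite logarithmic moment, the function $T*L-(T*L)(0)$ belongs to
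\[
\mathcal K=\big\{U:\ U(0)=0,\ \operatorname{Lip}U\le CP,\ |U(u)|\le CP\log(2+|u|)\big\}.
\]
This set is convex, and compact for locally uniform convergence. Given $U\in\mathcal K$, there is a unique real $m$ for which $L_U=\log(1+e^{m+U-V})$ has mass $2\pi P$. This number is bounded and continuous in $U$. The map $U\mapsto T*L_U-(T*L_U)(0)$ is thus continuous from $\mathcal K$ to itself. By the Schauder--Tychonoff theorem it has a fixed point, which solves \eqref{YY} with $\mu=m-(T*L_U)(0)$.

For any solution, $\varepsilon-V=O(\log(2+|u|))$. For two solutions with the same $P$, inequality \eqref{neg} gives
\[
0\le\int(L_1-L_2)(\varepsilon_2-\varepsilon_1)=\int(L_1-L_2)\,T*(L_1-L_2)\le0 .
\]
Hence $L_1=L_2$. By compactness and uniqueness, the solution for the potential $V+\xi g$ depends continuously on $(P,\xi)$, and $f$ has a Gaussian bound which is locally uniform in these parameters.

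\medskip\noindent{\bf II. The linear equation.}
Write $\rho_*=\sqrt f\,\eta$, and let $\mathsf A$ be the Hilbert--Schmidt operator with kernel $\sqrt{f(u)}\,T(u-v)\sqrt{f(v)}$. Equation \eqref{lin} and the normalisation become
\[
(1-\mathsf A)\eta=\frac\nu{2\pi}\sqrt f,\qquad\langle\eta,\sqrt f\rangle=1 .
\]
By \eqref{neg}, the form of $1-\mathsf A$ is at least $1$ on the orthogonal complement of $\sqrt f$. The system therefore has a unique solution $(\eta,\nu)\in L^2(\R)\times\R$, and it depends continuously on $(P,\xi)$.

We must check positivity. The function $\sigma=\nu/2\pi+T*\rho_*$ equals $\pi^{-1}\log(1+|u|)+O(1)$, so it attains its minimum $\sigma_0$. By \eqref{holes}, $\sigma=K*((1-f)\sigma)$. If $\sigma_0\le0$, then $(1-f)\sigma\ge\sigma_0$ everywhere, with strict inequality for large $|u|$. This would give $\sigma>\sigma_0$ everywhere, which is absurd. Hence $\sigma>0$, and $\rho_*=f\sigma$ is admissible. We write $\nu(P)$ and $\mu(P)$ for the values thus obtained.

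\medskip\noindent{\bf III. The variational problem.}
For $0\le\rho\le\sigma$ one has $\sigma s(\rho/\sigma)\le\rho\varepsilon+\sigma L$, with equality exactly when $\rho=f\sigma$. Integrating and using \eqref{YY}, we find, for every $\nu$ and every admissible $\rho$,
\[
S_\nu(\rho)-\int V\dd\rho\le\nu P-\mu(P).
\]
By step II, equality holds exactly when $\nu=\nu(P)$ and $\rho=\rho_*$. Writing $\varphi(\nu)$ for $\varphi(\nu,V)$, we deduce that
\begin{equation}\label{tangent}
\varphi(\nu)\le\nu P-\mu(P)=\varphi(\nu(P))+P\big(\nu-\nu(P)\big).
\end{equation}
This shows that $\nu(P)$ is nonincreasing. It is also injective, since the maximiser determines $f=\rho_*/\sigma_{\rho_*}$, and hence $P$.

For every $\nu$, the uniform density on a sufficiently long interval is admissible, so $\varphi(\nu)>-\infty$. For a fixed bounded density of compact support, $S_\nu\to\infty$ as $\nu\to\infty$, so $\varphi$ is unbounded above. On the other hand, \eqref{tangent} with $P=1$ shows that $\varphi$ is bounded above on bounded sets. If $\nu(P)$ stayed bounded as $P\to\infty$, then \eqref{tangent} would give $\varphi(\nu)=-\infty$ for $\nu<\inf_P\nu(P)$. If it stayed bounded as $P\to0$, then \eqref{tangent} would make $\varphi$ bounded above. Thus the continuous function $\nu(P)$ maps $(0,\infty)$ onto $\R$.

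Finally, fix $\nu$, and let $\rho_\xi$ be the maximiser for $V+\xi g$. Since $\nu(P,\xi)$ is jointly continuous and strictly monotone in $P$, the corresponding value of $P$ is continuous in $\xi$. Hence $\rho_\xi$ is continuous in $L^1(\R)$. The inequalities
\[
-\xi\int g\dd\rho_0\le\varphi(\nu,V+\xi g)-\varphi(\nu,V)\le-\xi\int g\dd\rho_\xi
\]
prove differentiability at $\xi=0$. Since $V$ is arbitrary, it holds for every $\xi$. \qed

\end{document}
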